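# Phase transitions and mirror-symmetry breaking for radial pair potentials of finite range

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$ we construct smooth, compactly supported, superstable radial pair potentials for which a gas of identical particles in $\mathbb R^d$ has a phase transition. For one potential the density jumps at a critical activity, at every sufficiently low temperature. For a second, reflection symmetry is spontaneously broken. For a third, the canonical free energy has a corner in the temperature throughout an interval of densities. A hard core may be added, so in the plane the particles can be hard disks with a smooth tail of finite range.

## 1. Introduction

### 1.1 Background

The basic model of classical matter consists of identical particles in $\mathbb R^d$ with energy
$$H(X)=\sum_{\{x,y\}\subset X}V(|x-y|).$$
In the plane, short-range systems of this kind cannot break translation symmetry. This was proved by Fröhlich and Pfister [FP] and, with hard cores, by Richthammer [R1]. Richthammer [R2] then gave a logarithmic lower bound on the mean square displacement of hard disks. As he points out, planar systems are nevertheless believed to order, but this had not been shown for any realistic particle system.

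For $V$ of finite range, two more basic questions have, to our knowledge, remained open in every dimension $d\ge2$. Can there be a phase transition at all? Can any Euclidean symmetry be spontaneously broken? Each known result gives up some feature of the model.

* **Several species.** Ruelle [Ru2] proved a transition for the Widom–Rowlinson mixture; see also [BKL, GH].
* **Many-body forces.** Lebowitz, Mazel and Presutti [LMP] use a four-body repulsion, and Dereudre and Renaud-Chan [DR] use saturated interactions. Orientational order is known for models with a built-in lattice structure [HMR, Ga].
* **No Euclidean invariance.** He, Jauslin, Lebowitz and Peled [HJLP] treat a finite-range pair interaction defined through a fixed partition of space into boxes.
* **Infinite range.** Johansson [J] treats slowly decaying potentials on the line. Two recent preprints of OpenAI [O1, O2] address Simon's continuum problem [S] with radial pair potentials in $\mathbb R^3$ of infinite range. The better tail bound is $O(r^{-3-1/32})$.
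* **Curved space.** Bowen, Michelen and Perkins [BMP] prove a transition for hard disks in the hyperbolic plane.

We answer both questions affirmatively.

### 1.2 Results

Let $dX=\sum_N\frac1{N!}dx_1\cdots dx_N$. A *Gibbs measure* at inverse temperature $\beta$ and activity $z$ is a law on locally finite subsets of $\mathbb R^d$ that satisfies the DLR equations for the weight $z^{\#X}e^{-\beta H(X)}dX$. The pressure and the canonical free energy are the following limits along cubes:
$$p(\beta,z)=\lim\frac1{|\Lambda|}\log\int_{X\subset\Lambda}z^{\#X}e^{-\beta H}dX,\qquad f(\beta,\rho)=-\lim\frac1{\beta|\Lambda|}\log\int_{X\subset\Lambda,\ \#X=\lfloor\rho|\Lambda|\rfloor}e^{-\beta H}dX .$$
Call $V$ *admissible* if $x\mapsto V(|x|)$ belongs to $C_c^\infty(\mathbb R^d)$ and $V$ is superstable. The latter means that $H(X)\ge a\sum_uN_u^2-a'\#X$ with $a>0$, where $N_u$ are the occupation numbers of a cubic grid.

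Fix $d\ge2$.

**Theorem 1 (first-order transition).** There are an admissible $V$ and $\beta_0$ with the following property. For every $\beta\ge\beta_0$ there is an activity $z_c(\beta)$ with two isometry-invariant Gibbs measures, of densities $\rho_2>\frac32\rho_1>0$. The pressure $p(\beta,\cdot)$ is not differentiable at $z_c(\beta)$.

**Theorem 2 (mirror-symmetry breaking).** There are an admissible $V$, $\beta_0$ and $0<z_-<z_+$ with the following property. Whenever $\beta\ge\beta_0$ and $ze^\beta\in[z_-,z_+]$, some Gibbs measure is invariant under all translations and rotations, but under no reflection.

**Theorem 3 (canonical singularity).** There are an admissible $V$ and a nonempty open interval of densities $\rho$ on which $\partial_\beta^-f(1,\rho)>\partial_\beta^+f(1,\rho)$.

*All three theorems also hold for potentials that equal $+\infty$ on some interval $[0,\sigma)$ and agree with an admissible potential on $[\sigma,\infty)$.*

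Theorem 3 gives the singularity of [O1, O2] with compact support in place of a power tail, and in every dimension $d\ge2$.

Our potentials are engineered and have many narrow wells and barriers. We do not prove a transition for pure hard disks or for the Lennard-Jones gas, and we do not prove orientational order.

### 1.3 The idea

Narrow wells bind the particles, which we call *atoms*, into tiny and nearly rigid molecules of prescribed shapes. At larger distances $V$ is nonnegative, and it is positive on a fine comb $F$ of distances. We choose $F$ and the shapes so that two like molecules almost never have a pair of atoms at a distance in $F$, while two nearby unlike molecules almost always do. This is possible even when the two shapes are mirror images. The molecules then form a small perturbation of a Widom–Rowlinson mixture, to which Pirogov–Sinai theory applies.

We write $\#$ for cardinality, and $|\cdot|$ for Euclidean norm or measure.

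## 2. Shapes that recognise each other

Let $G$ be the group of isometries $gx=Qx+t$, and let $G^\pm=\{\det Q=\pm1\}$. We use the measure $dg=dt\,dQ$, where $dQ$ is Haar probability measure on $O(d)$. It is invariant under left and right multiplication and under inversion. Put $G_0=\{g:|t|\le1/4\}$.

The letter $F$ always denotes a finite union of open intervals in $(0,1/2)$. For finite nonempty $S,T\subset\mathbb R^d$ define the *conflict set*
$$\mathcal C_F(S,T)=\{g:\ |x-gy|\in F\text{ for some }x\in S,\ y\in T\}.$$
Note that $\mathcal C_F(T,S)=\mathcal C_F(S,T)^{-1}$.

For almost every $g$, no distance $|x-gy|$ is an endpoint of $F$. For such $g$, membership in $\mathcal C_F(S',T')$ is the same for all $S',T'$ sufficiently close to $S,T$ in the Hausdorff metric. Hence, whatever the cardinalities of $S'$ and $T'$,
$$|\mathcal C_F(S',T')\,\triangle\,\mathcal C_F(S,T)|\to0\quad\text{as }S'\to S,\ T'\to T.\tag{2.1}$$

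**Proposition 2.1.** Let $\eta>0$ and let $\varepsilon>0$ be sufficiently small.

(a) For each $q\ge2$ there are $F\supset(0,3\varepsilon)$ and finite sets $M_1,\dots,M_q\subset B(0,\varepsilon/2)$ such that
$$|\mathcal C_F(M_i,M_i)|<\eta,\qquad |G_0\setminus\mathcal C_F(M_i,M_j)|<\eta\quad(i\ne j).\tag{2.2}$$

(b) There are $F\supset(0,3\varepsilon)$ and finite sets $M_1,M_2\subset B(0,\varepsilon/2)$, mirror images of each other, such that (2.2) holds with both sets intersected with $G^+$.

The proof uses three lemmas. The first is a version of the "Venetian blind" construction of Davies [Da] and Falconer [Fa]. We write $\alpha\cdot E=\{\alpha\cdot x:x\in E\}$.

**Lemma 2.2.** Let $e_1,\dots,e_d$ be a basis. Let $I$ be the set of unit vectors $\alpha$ for which the numbers $\alpha\cdot e_j$ are all positive or all negative. There is a compact set $E$ with $|\alpha\cdot E|>0$ for almost every $\alpha\in I$, and $|\alpha\cdot E|=0$ for every unit vector $\alpha\notin I$.

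*Proof.* Let $w_0,w_1,\dots$ run repeatedly around the closed polygon $e_1e_2\dots e_de_1$, traversing each side in $4^s$ equal steps during lap $s=1,2,\dots$. If the index $m$ belongs to lap $s$, put $L_m=2^s$. Put
$$N_m=4^{m+1},\qquad n_m=N_0\cdots N_{m-1},\qquad \ell_m=L_m/n_m.$$

Stage $m$ of the construction consists of $n_m$ translates of the segment $[0,\ell_m]w_m$. Stage $0$ is a single segment. To pass to stage $m+1$, replace each segment $x+[0,\ell_m]w_m$ by its $N_m$ children
$$x+\tfrac{j+U}{N_m}\ell_mw_m+[0,\ell_{m+1}]w_{m+1},\qquad0\le j<N_m .$$
Here $U$ is uniform on $[0,1]$ and is chosen independently for each parent.

Let $\pi_m$ be normalised length measure on stage $m$, counted with multiplicity. One step moves mass by at most $C\ell_m/N_m$. So the stages converge to a compact set $E$, the measures $\pi_m$ converge to a probability measure $\pi$ on $E$, and
$$|\alpha\cdot E|\le L_m\big(|\alpha\cdot w_m|+C/N_m\big)\quad\text{for all }m.$$
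If $\alpha\notin I$, then $\alpha\cdot w$ vanishes somewhere on the polygon. Each lap $s$ then contains an $m$ with $|\alpha\cdot w_m|\le C4^{-s}$, and so $|\alpha\cdot E|=0$.

Now let $\alpha\in I$, and let constants depend on $\alpha$. We may assume that $\alpha\cdot w\ge c>0$ on the polygon. Let $f_m$ be the density of the image of $\pi_m$ under $x\mapsto\alpha\cdot x$. Given stage $m$, the mean of $f_{m+1}$ is $f_m$ convolved with a probability density, so its $L^2$ norm is at most $\|f_m\|_2$.

To bound the variance, put $a=\ell_m\,\alpha\cdot w_m/N_m$ and $b=\ell_{m+1}\,\alpha\cdot w_{m+1}$. Both are comparable to $\ell_m/N_m$, and $b/a$ is within $C|w_{m+1}-w_m|$ of $1$ or $2$. The children of one parent contribute to $f_{m+1}(\alpha\cdot x+u)$ the amount
$$(n_mN_mb)^{-1}\,\#\{0\le j<N_m:(j+U)a\in[u-b,u]\}.$$
For $b\le u\le N_ma$, the count takes at most two consecutive integer values and has mean $b/a$. Its variance is therefore at most $\operatorname{dist}(b/a,\mathbb Z)$. For other $u$ the count is bounded, and it vanishes outside a set of length $2b$. Summing over the $n_m$ independent parents gives
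$$\mathbb E\|f_{m+1}\|_2^2\le\mathbb E\|f_m\|_2^2+\frac C{L_m}\Big(|w_{m+1}-w_m|+\frac1{N_m}\Big).$$
The increments are summable. By Fatou's lemma $\liminf\|f_m\|_2<\infty$ almost surely. The projection of $\pi$ then has an $L^2$ density, and $|\alpha\cdot E|>0$. Fubini's theorem gives a realisation that works for almost every $\alpha\in I$. ∎

A *sector* is a set $\Omega=\{r\alpha:r\in J,\ \alpha\in I\}$, where $J$ is an open interval with closure in $(0,1/2)$, and $I$ is either the whole sphere or a set as in Lemma 2.2. Every $x$ with $0<|x|<1/2$ lies in sectors contained in arbitrarily small neighbourhoods of $\{x,-x\}$.

**Lemma 2.3 (lock and key).** For every sector $\Omega$ and $\eta>0$ there are $F$ and finite sets $S,T\subset B(0,\eta)$ with
$$|\mathcal C_F(S,T)\,\triangle\,\{g:t\in\Omega\}|<\eta,\qquad|\mathcal C_F(S,S)|<\eta,\qquad|\mathcal C_F(T,T)|<\eta.$$

*Proof.* It suffices to obtain errors $O(\eta)$. Take $E$ from Lemma 2.2, or a closed ball if $I$ is the sphere. Scale it so that $\operatorname{diam}E\le\eta$.

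For a finite set $T_0$ and unit vectors $\alpha,\alpha'$, let $\varphi(\alpha,\alpha')$ be the measure of the image of $\alpha\cdot E-\alpha'\cdot T_0$ in $\mathbb R/\mathbb Z$. It vanishes for $\alpha\notin I$. Let $T_0$ increase along a dense sequence in the unit ball. If $|\alpha\cdot E|>0$, then $\varphi$ increases to $1$, by the Lebesgue density theorem. Fix $T_0$ with $\iint|\varphi-1_I(\alpha)|\,d\alpha\,d\alpha'<\eta$.

For $\delta>0$ let $S_0\subset E$ be a finite $\delta/2$-net. For $A,B\in\{S_0,T_0\}$ let $\varphi_{A,B}(\alpha,\alpha')$ be the measure of the $\delta$-neighbourhood of $\alpha\cdot A-\alpha'\cdot B$ in $\mathbb R/\mathbb Z$. Since $E$ is compact, $\varphi_{S_0,T_0}\to\varphi$ pointwise as $\delta\to0$. Also
$$\varphi_{S_0,S_0}\le2\eta+2\delta,\qquad\varphi_{T_0,T_0}\le2\delta(\#T_0)^2.$$
Fix $\delta$ so small that both bounds are at most $3\eta$ and $\iint|\varphi_{S_0,T_0}-1_I|<2\eta$.

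Finally put $S=S_0/K$, $T=T_0/K$ and $F=\{r\in J:\operatorname{dist}(Kr,\mathbb Z)<\delta\}$. Write $t=r\alpha$ and $\alpha'=Q^{\mathsf T}\alpha$. Under $dg$, given $r$, the vectors $\alpha$ and $\alpha'$ are independent and uniform. For $x\in A$ and $y\in B$,
$$K\,|x/K-g(y/K)|=|Kt+Qy-x|=Kr-(\alpha\cdot x-\alpha'\cdot y)+O(1/(Kr)).$$
As $K\to\infty$, the phase $Kr$ equidistributes modulo $1$, by the Riemann–Lebesgue lemma. So for every measurable $\mathcal U\subset G$,
$$|\mathcal C_F(A/K,B/K)\cap\mathcal U|\to\int_{\mathcal U}1_J(r)\,\varphi_{A,B}(\alpha,\alpha')\,dg.$$
A large $K$ proves the lemma. ∎

**Lemma 2.4 (independent channels).** Let $(a_c,b_c,\Omega_c)$ be finitely many triples, each consisting of two points and a sector, and let $\eta>0$. There are a single $F$ and finite *groups* $S_c\subset B(a_c,\eta)$, $T_c\subset B(b_c,\eta)$ such that
$$|\mathcal C_F(S_c,T_c)\,\triangle\,\{g:gb_c-a_c\in\Omega_c\}|<\eta .$$
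Moreover $|\mathcal C_F(A,B)|<\eta$ for every pair of groups $(A,B)$, equal or not, that is not of the form $(S_c,T_c)$ or $(T_c,S_c)$.

*Proof.* Start with $S_c=\{a_c\}$ and $T_c=\{b_c\}$, and treat the indices in turn. At step $c$ let $N$ be the total number of points in the current groups. Apply Lemma 2.3 to $\Omega_c$ with accuracy $\eta_c$. Call the resulting distance set $F_c$, and put $S_c=a_c+S$ and $T_c=b_c+T$. By invariance of $dg$, the three estimates of that lemma carry over, with $t$ replaced by $gb_c-a_c$.

The measure $|\mathcal C_{F_c}(A,\{y\})|$ does not depend on $y$. Taking $y\in A$ shows that it is less than $\eta_c$ for $A=S_c$ and $A=T_c$. It is therefore also less than $\eta_c$ when $A$ is a single point. A union bound now gives $|\mathcal C_{F_c}(A,B)|\le N^2\eta_c$ for all pairs of current groups other than $(S_c,T_c)$ and $(T_c,S_c)$.

By (2.1), a small $\eta_c$ also ensures that step $c$ changes the conflict sets of the earlier $F_{c'}$ as little as we wish. Take $F=\bigcup_cF_c$, so that $\mathcal C_F=\bigcup_c\mathcal C_{F_c}$. ∎

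**Proof of Proposition 2.1.** Adding $(0,3\varepsilon)$ to $F$ changes the conflict sets by measure $O(\varepsilon^d)$, so we may ignore that requirement. It suffices to obtain errors $O(\eta)$. We apply Lemma 2.4 with an accuracy chosen after the number of channels is fixed.

(a) Use one channel $c$ for each pair $i<j$, with $a_c=b_c=0$ and $\Omega_c=\{r_0<|x|<1/3\}$ for a small $r_0$. Put $S_c$ into $M_i$ and $T_c$ into $M_j$. No $M_i$ receives both groups of a channel, so (2.2) follows.

(b) Fix $O\in O(d)$ with $\det O=(-1)^{d+1}$. Every $U\in O(d)$ satisfies
$$\det(1-U)=(-1)^d\det U\,\det(1-U).$$
Hence $1-QO$ is singular whenever $\det Q=1$. If $\det Q=-1$, then $QO$ ranges over the component of $O(d)$ containing $-1$. By analyticity, $1-QO$ is invertible for almost every such $Q$. Let $B=B(0,\varepsilon/4)$ and put
$$\mathcal E_g=\{g(Os)-s:s\in B\}=t-(1-QO)B.$$
This set lies in a hyperplane for $g\in G^+$, and is open for almost every $g\in G^-$.

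Let $Z$ be a long initial segment of a dense sequence in $B(0,1/3)\setminus\{0\}$. Then $\mathcal E_g$ meets $Z$ for all $g\in G_0\cap G^-$ outside a set of measure $\eta$.

Let $\Omega\supset Z$ be a finite union of sectors contained in the $r$-neighbourhood of $Z\cup(-Z)$. For fixed $Q$ with $\det Q=1$, the set of $t$ for which $\mathcal E_g$ meets $\Omega$ has measure at most $Cr\,\#Z$. Choose $r$ so that this is less than $\eta$.

Since $\Omega$ is open, there is a finite $\Sigma\subset B$ for which
$$\mathcal U=\{g:\ g(Os)-s\in\Omega\text{ for some }s\in\Sigma\}$$
covers $G_0\cap G^-$ up to measure $2\eta$. By construction $|\mathcal U\cap G^+|<\eta$.

Use one channel $(s,Os,\Omega')$ for each $s\in\Sigma$ and each of the sectors $\Omega'$ making up $\Omega$. Let $M_1$ be the union of all the groups. Then $\mathcal C:=\mathcal C_F(M_1,M_1)$ equals $\mathcal U\cup\mathcal U^{-1}$ up to measure $\eta$. So $|\mathcal C\cap G^+|$ and $|(G_0\cap G^-)\setminus\mathcal C|$ are $O(\eta)$.

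Put $M_2=RM_1$, where $R$ is a linear reflection. Then $\mathcal C_F(M_2,M_2)=R\,\mathcal C R$ and $\mathcal C_F(M_1,M_2)=\mathcal CR$, which proves (b). ∎

## 3. The potential

We work in *setting (a)* with $q\in\{2,3\}$, or in *setting (b)* with $q=2$, according to the two parts of Proposition 2.1. We take $\varepsilon\le1/100$.

By (2.1), we may add points near existing points and perturb all points slightly. We can therefore prescribe any sufficiently large sizes $n_i=\#M_i$, with $n:=\min n_i\ge2d+1$. We can also make all coordinates of all points algebraically independent over $\mathbb Q$. In setting (b) we do this for $M_1$ only, and keep $M_2$ as its mirror image.

Let $D_i$ be the set of distances between distinct points of $M_i$. In setting (b) we have $D_1=D_2$, and the wells defined below are the same for both types.

### 3.1 The distances determine the shapes

The next lemma is in the spirit of unlabelled distance reconstruction [BK, GGTZ].

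**Lemma 3.1.** If $X$ has at least $2d+1$ points and all its distances lie in $\bigcup_iD_i$, then $X$ is congruent to a subset of one $M_i$.

*Proof.* In setting (b), discard $M_2$. The distances within the sets $M_i$ are all distinct. So each pair of points of $X$ has a unique *label*, namely the edge of the same length inside some $M_i$.

Take $d+2$ points of $X$, and let $\Gamma$ be the graph formed by the labels of their pairs. It has at most $\binom{d+2}2$ edges. Suppose $\Gamma$ is not the complete graph $K_{d+2}$. Then every nonempty subgraph has a vertex of degree at most $d$. So the vertices can be ordered so that each has at most $d$ earlier neighbours. The Jacobian of the squared edge lengths of $\Gamma$ is then block triangular of full row rank. These squared lengths are therefore algebraically independent.

The Cayley–Menger determinant of the $d+2$ points vanishes. It is an integer polynomial in the squared edge lengths of $\Gamma$, so this polynomial is identically zero. Setting all variables equal to $1$ would give the regular $(d+1)$-simplex zero volume, a contradiction. Thus $\Gamma=K_{d+2}$.

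Any two pairs lie in a common set of $d+2$ points, so the labelling is injective. Every triangle of $X$ is the intersection of two sets of $d+2$ points. Its three labels thus form the intersection of two complete graphs, which must be a triangle.

The labels of the pairs containing a given $x\in X$ are therefore pairwise adjacent. There are at least four of them, so they share a vertex $\phi(x)$. The map $\phi$ is injective, because the three edges of a triangle have no common vertex. Hence $\{x,y\}$ has label $\{\phi(x),\phi(y)\}$, and $\phi$ is an isometric embedding into one $M_i$. ∎

### 3.2 Definition of $V$

Let $\sigma$ be half the smallest element of $\bigcup D_i$. Let $W_i$ be the open $2\kappa$-neighbourhood of $D_i$, and put $W=\bigcup W_i$. For small $\kappa$, the intervals around the different distances have disjoint closures contained in $(\sigma,\varepsilon)$.

Call a set *bonded* if all its distances lie in $W$. Bonded sets have bounded cardinality. Given $\delta>0$, Lemma 3.1 and compactness imply the following for small $\kappa$. Every bonded set of at least $n$ points is, point by point, within $\delta$ of a congruent copy of a subset of one $M_i$, and all its distances lie in $W_i$.

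A *molecule of type $i$* is a set of $n_i$ points with all distances in $W_i$. In setting (b) we also require it to be close to $gM_i$ for some $g\in G^+$. For small $\delta$ this assigns a unique type. Indeed, the distances determine the matching with the points of $M_1$, and the orientation of one simplex then determines the type.

Choose $0<\kappa_i\le\kappa$, and a smooth function $V$, constant near $0$, such that:

1. $V=-2/(n_i-1)$ on the closed $\kappa_i$-neighbourhood of $D_i$, and $V>-2/(n_i-1)$ on the rest of $W_i$;
2. $V\ge V_*$ on $[0,2\varepsilon]\setminus W$;
3. for $r>2\varepsilon$ we have $V(r)\ge0$, with $V(r)>0$ exactly when $r\in F$.

The height $V_*$ depends only on $d,\sigma,\varepsilon$ and is chosen in Lemma 3.2. We fix $V$ on $[2\varepsilon,\infty)$ before choosing $\delta$ and $\kappa$. The range of $V$ is at most $1/2$.

For Theorem 3 we also adjust the depths of the wells. Take smooth functions $0\le\chi_i\le1$, equal to $1$ on $W_i$ and with disjoint supports in $(\sigma,\varepsilon)$. We use the potential and activity
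$$V^h=V-\frac1\beta\sum_ih_i\binom{n_i}2^{-1}\chi_i,\qquad z=\bar ze^{-\beta}.$$
For Theorems 1 and 2 we take $h=0$, so that $V^h=V$.

The parameters $(\bar z,h)$ range over a compact subset of $(0,\infty)\times\mathbb R^q$, fixed before $\beta$ is taken large. From now on $H$ is the energy for $V^h$, $H_0$ is the energy for $V$, and $w(X)=z^{\#X}e^{-\beta H(X)}$.

### 3.3 Only molecules have appreciable weight

The *clusters* of a configuration are its connected components when atoms at distance at most $2\varepsilon$ are joined. Different clusters interact nonnegatively.

**Lemma 3.2.** For large $V_*$ and $\beta$, the potential $V^h$ is superstable. There is $c>0$ such that every finite cluster $A$ that is not a molecule satisfies
$$w(A)\le\zeta^{\#A},\qquad\zeta:=e^{-c\beta}.\tag{3.1}$$

*Proof.* Call a pair at a distance in $[0,2\varepsilon]\setminus W$ a *clash*. Suppose no atom within $\varepsilon$ of an atom $x$ belongs to a clash. Then the neighbours of $x$ lie within $\varepsilon$ of $x$, and their neighbours lie within $2\varepsilon$ of $x$. So the cluster of $x$ consists of $x$ and its neighbours, and it is bonded.

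Consider first a cluster $A$ with $N\ge1$ clashes. By the preceding remark, every atom of $A$ is within $\varepsilon$ of one of at most $2N$ atoms. Use a grid of cubes of diameter less than $\sigma$, with occupation numbers $N_u$. At most $CN$ cubes are occupied, and $\sum_u\binom{N_u}2\le N$. Thus $\sum N_u^2\le CN$, and at most $CN$ pairs are at distance at most $\varepsilon$. Here $C=C(d,\sigma,\varepsilon)$.

Only these pairs can have negative energy, and each has energy at least $-1$. Each clash has energy at least $V_*-1$. For large $V_*$ we get $H(A)\ge\sum N_u^2$.

Now let $A$ be a bonded cluster of $\ell$ atoms. If $\ell<n$, then $H_0(A)\ge-\ell(\ell-1)/(n-1)$. If $\ell\ge n$, then all distances lie in one $W_i$, we have $\ell\le n_i$, and $H_0(A)\ge-\ell(\ell-1)/(n_i-1)$. So $H_0(A)\ge-\ell$ always, and $H_0(A)\ge-\ell+\ell/\max n_i$ unless $A$ is a molecule. Also $H(A)=H_0(A)+O(1/\beta)$.

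These bounds give (3.1). Different clusters occupy different cubes, and bonded clusters have $N_u\le1$. Hence $H(X)\ge\sum N_u^2-3\#X$. ∎

Replacing $V$ by $+\infty$ on $[0,\sigma)$ only sets the weight of some clusters with clashes to zero. Everything below applies unchanged to this hard-core version.

### 3.4 The molecules form a Widom–Rowlinson mixture

Fix an integer $k\ge16\sqrt d$. Divide each *block* $B_x=x+[-\frac12,\frac12)^d$, $x\in\mathbb Z^d$, into $k^d$ congruent cubic *cells*. Two cells are adjacent if their closures meet. A molecule belongs to the cell containing its barycentre.

Let $\nu_i$ be the measure $w(m)\,dm$ on molecules of type $i$. Its mass per cell is
$$\lambda_i=\bar z^{\,n_i}e^{h_i}v_i(\beta),\qquad v_i(\beta)=\int_{\text{type }i,\text{ in one cell}}e^{-\beta(H_0(m)+n_i)}\,dm.\tag{3.2}$$
We have $H_0(m)+n_i\ge0$, with equality exactly when all distances of $m$ are within $\kappa_i$ of $D_i$. So as $\beta\to\infty$, $v_i(\beta)$ decreases to the volume $v_i>0$ of this set of molecules. The number $v_i$ is continuous in $\kappa_i$ and tends to $0$ as $\kappa_i\to0$.

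For finite sets $A,A'$ put
$$b(A,A')=1\{\operatorname{dist}(A,A')>2\varepsilon\}\exp\Big(-\beta\sum_{x\in A,\,y\in A'}V(|x-y|)\Big)\in[0,1].$$

**Lemma 3.3.** Given $\eta>0$, the shapes and $\kappa$ can be chosen so that the following holds for all $\kappa_i\le\kappa$ and all large $\beta$. Let $m'$ be any molecule of type $j$, and let $m$ be sampled from $\nu_i$ restricted to a cell $\Delta$ and normalised. Then
$$\begin{aligned}\mathbb E[1-b(m,m')]&\le\eta&&\text{if }i=j,\\ \mathbb E\,b(m,m')&\le\eta&&\text{if }i\ne j\text{ and }m'\text{ is in }\Delta\text{ or an adjacent cell.}\end{aligned}\tag{3.3}$$

*Proof.* Use Proposition 2.1 with accuracy $\eta/(4k^d)$. The measure $\nu_i$ is invariant under $G$ in setting (a), and under $G^+$ in setting (b). So $m$ is obtained from a random centred molecule by applying an independent Haar element of $O(d)$, respectively $SO(d)$, and then a uniform translation in $\Delta$.

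Condition on the centred molecule. Then $b(m,m')=b(\tilde M_j,g\tilde M_i)$, where $\tilde M_i,\tilde M_j$ are within $\delta$ of $M_i,M_j$, and $g$ has density at most $2k^d$. In setting (b), $g\in G^+$. If the cells are equal or adjacent, then $|g(0)|\le1/8+2\varepsilon$, so $g\in G_0$.

Let $\delta\to0$ and $\beta\to\infty$. By property 3 and the remark before (2.1), for almost every $g$,
$$b(\tilde M_j,g\tilde M_i)\to1\{g\notin\mathcal C_F(M_j,M_i)\},$$
uniformly in $\tilde M_i,\tilde M_j$. Both sides equal $1$ when $|g(0)|>1$. Dominated convergence and (2.2) give (3.3). ∎

## 4. Coexistence

From now on, a molecule of a configuration means a cluster that is a molecule. All other atoms are *free*.

**Proposition 4.1.** There are $\lambda\ge1000$ and $\eta>0$, depending only on $d$, with the following property. Suppose that (3.1) holds with $\zeta\le\eta$, that (3.3) holds, and that $|\lambda_i-\lambda|\le3$ for all $i$. Then there are numbers $P_1,\dots,P_q$, continuous in $(\bar z,h)$, with $|P_i-\lambda_i|\le1/4$. In setting (b), $P_1=P_2$.

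If all the $P_i$ are equal, there are Gibbs measures $\mu_1,\dots,\mu_q$ with finite clusters and bounded correlation functions of each order. They are $G$-invariant in setting (a) and $G^+$-invariant in setting (b). The mean number $a_{ij}$ of molecules of type $j$ per cell under $\mu_i$ satisfies
$$|a_{ij}-\lambda\delta_{ij}|\le\lambda/100.\tag{4.1}$$

The constants are thus chosen in this order: $k$; $\lambda$; $\eta$; the shapes; $V$ beyond $2\varepsilon$; $\kappa$; the $\kappa_i$; and finally $\beta$.

The proof uses truncated contour weights as in Zahradník [Z], allowing signed weights as in [BI]. In Steps 1–5, $C$ depends only on $d$.

### Step 1: a lattice system

Let $\omega_x$ consist of the molecules and free atoms in the block $B_x$. Let $d\omega_x$ be the unnormalised Poisson measure with intensities $\nu_i$ for the molecules and Lebesgue measure for the free atoms. Write $Y$ for the set of all free atoms.

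The decomposition of a finite configuration into molecules and free atoms is unique. Therefore
$$w(X)\,dX=\prod_xu_x\prod_xd\omega_x,\tag{4.2}$$
where
$$u_x=\prod_{m\in\omega_x}\Big(b(m,Y)\prod_{m'\ne m}b(m,m')^{1/2}\Big)\prod_{y\in Y\cap B_x}\Big(z\,e^{-\frac\beta2\sum_{y'\in Y\setminus\{y\}}V^h(|y-y'|)}\,\iota_y\Big).$$
Here $m'$ runs over all other molecules, and $\iota_y$ is the indicator that the cluster of $y$ in $Y$ is not a molecule. The factor $u_x\ge0$ depends only on the blocks in $N(x)=\{x':\|x'-x\|_\infty\le1\}$. Lattice distances and connectivity below refer to $\|\cdot\|_\infty$.

A cell has *type $i$* if it contains at least one molecule, all its molecules have type $i$, and it contains no free atom. Any other nonempty cell is *mixed*. A site has *label* $i$ if all cells of its block have type $i$, and label $0$ otherwise. The $d\omega_x$-mass of label $i\ge1$ is
$$\theta_i=(e^{\lambda_i}-1)^{k^d}.$$

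### Step 2: contours

Call $x$ *pure* if the labels on $N(x)$ are equal and nonzero. In that case $u_x\le1$. At every pure site write $u_x=1+(u_x-1)$, expand the product, and *mark* the sites at which the second summand is chosen. A term of the expansion is specified by its labels and marks. Its factor at $x$ is $\tilde u_x=u_x$ if $x$ is not pure, $\tilde u_x=u_x-1$ if $x$ is marked, and $\tilde u_x=1$ otherwise.

Call $x$ *correct* if it is pure and $N(x)$ contains no mark. A *contour* $\gamma$ is a connected component $\bar\gamma$ of $\bigcup_{x\text{ incorrect}}N(x)$, together with its labels and marks. Put $|\gamma|=\#\bar\gamma$.

A factor $\tilde u_x\ne1$ occurs only at an incorrect site, and then $N(x)$ lies in one contour. So the integral of a term factorises. Each site of label $i$ outside the contours contributes $\theta_i$, and each contour contributes
$$\Phi(\gamma)=\int1\{\text{the labels are those of }\gamma\}\prod_{x\in\bar\gamma}\tilde u_x\,d\omega_x .$$

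### Step 3: the Peierls bound

We claim that for any prescribed $\tau$, if $\lambda$ is large and then $\eta$ is small,
$$|\Phi(\gamma)|\le\big(e^{-\tau}\min_i\theta_i\big)^{|\gamma|}.\tag{4.3}$$

A block is not pure if it contains a free atom, or a molecule with an unlike molecule in the same or an adjacent cell. By (3.1),
$$\prod_{x\in\bar\gamma}|\tilde u_x|\le\zeta^{\#Y}\prod_{x\text{ marked}}(1-u_x)\ {\prod}'\,b(m,m').$$
Here everything refers to $\bar\gamma$, and $\prod'$ runs over pairs of unlike molecules in equal or adjacent cells.

Specify for every cell whether it is empty, mixed or of a given type. There are at most $C^{|\gamma|}$ possibilities. A cell with a type has mass at most $e^{\lambda+3}$, and an empty cell has mass $1$. For a mixed cell we retain its factors $\zeta$ and its internal factors $b$. A union bound over a free atom or an unlike pair, together with (3.3), bounds its mass by
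$$e^{1+\sum\lambda_j}\Big(\zeta+\big(\textstyle\sum\lambda_j\big)^2\eta\Big)\le1 .$$

A *defect* is one of the following:

* an empty or mixed cell;
* two adjacent cells of different types;
* the cells of $N(x)$, for a marked site $x$.

Normalise the measure in each cell that has a type. These cells are independent, and given their number, the molecules in each are independent samples as in Lemma 3.3. By (3.3), the factors $b$ between the two cells of a defect of the second kind have a product of mean at most $\eta$. For a defect of the third kind, $1-u_x\le\sum_{m\neq m'}(1-b(m,m'))$ has mean at most $C\lambda^2\eta$. So for small $\eta$, each defect gains a factor $e^{-\lambda}$ compared with the bound $e^{\lambda+3}$ per cell.

Every site of $\bar\gamma$ is within distance $3$ of a defect contained in $\bar\gamma$. We can therefore select at least $|\gamma|/C$ disjoint defects. Bounding all other factors between cells by $1$ gives
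$$|\Phi(\gamma)|\le\big(Ce^{\lambda k^d}e^{-\lambda/C}\big)^{|\gamma|}.$$
Since $\theta_i\ge e^{\lambda k^d}/C$, this proves (4.3).

### Step 4: truncated pressures

We use the standard algebra of contours [FV, §§7.2–7.3], which does not require positive weights. The label is constant and nonzero along the boundary of each component of $\mathbb Z^d\setminus\bar\gamma$. The *type* of $\gamma$ is the label of the infinite component. Let $\mathrm{Int}_j\gamma$ be the union of the finite components with label $j$, and let $\mathrm{Int}\,\gamma=\bigcup_j\mathrm{Int}_j\gamma$.

For finite $\Lambda\subset\mathbb Z^d$ with connected complement, let $Z_i(\Lambda)$ be the sum of the terms in $\Lambda$ with exterior label $i$ whose contours have distance greater than $1$ from $\Lambda^c$. Equivalently, the sites within distance $3$ of $\Lambda^c$ have label $i$ and are unmarked.

Summing over the marks shows that $Z_i(\Lambda)$ is the total mass of a **nonnegative** measure. This measure is (4.2), with label $i$ imposed on the boundary layer and $u_x$ replaced by $1$ at the pure sites of that layer.

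Resummation over external contours gives
$$Z_i(\Lambda)=\theta_i^{\#\Lambda}\,\Xi_i(\Lambda),\qquad\Xi_i(\Lambda)=\sum\prod_\gamma K(\gamma),\qquad K(\gamma)=\frac{\Phi(\gamma)}{\theta_i^{|\gamma|}}\prod_j\frac{Z_j(\mathrm{Int}_j\gamma)}{Z_i(\mathrm{Int}_j\gamma)},\tag{4.4}$$
provided the denominators do not vanish. The sum runs over families of contours of type $i$ at distance greater than $1$ from each other and from $\Lambda^c$.

At most $C^\ell$ contours of size $\ell$ contain or surround a given site. The cluster expansion ([KP]; see also [FV, Ch. 5 and §7.4]) therefore gives the following.

> For $\tau\ge\tau_0(d)$, consider real translation-invariant weights with $|K(\gamma)|\le e^{-\tau|\gamma|/2}$. The partition function $\Xi$ of any finite set of contours of type $i$ is positive. Deleting one contour $\gamma$ from the set changes $\log\Xi$ by at most $e^{-\tau|\gamma|/4}$. Moreover $|\log\Xi_i(\Lambda)-\psi_i\#\Lambda|\le\#\partial\Lambda$, where $\partial\Lambda$ is the outer boundary. Here $|\psi_i|\le1/8$, and $\psi_i$ is continuous under pointwise convergence of the weights.

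Define truncated weights $\hat K(\gamma)$ by induction on $\#\mathrm{Int}\,\gamma$. Evaluate the last formula in (4.4) using the partition functions $\hat Z$ built from the truncated weights already defined. Then clip the result to the interval $[-e^{-\tau|\gamma|/2},e^{-\tau|\gamma|/2}]$. The functions $\hat Z$ are positive, and the weights $\hat K$ are continuous in $(\bar z,h)$. With $\psi_i$ computed from $\hat K$, put
$$P_i=k^{-d}(\log\theta_i+\psi_i).$$

These numbers are continuous and satisfy $|P_i-\lambda_i|\le1/4$. In setting (b), reflection in a coordinate hyperplane exchanges the two types and preserves all weights. So $P_1=P_2$.

Assume from now on that the $P_i$ are equal. The sets $\partial\,\mathrm{Int}_j\gamma$ are disjoint subsets of $\bar\gamma$, so
$$\prod_j\frac{\hat Z_j(\mathrm{Int}_j\gamma)}{\hat Z_i(\mathrm{Int}_j\gamma)}\le e^{2|\gamma|}.$$
By (4.3), no clipping ever occurs. Induction gives $\hat Z=Z$ and $\hat K=K$.

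### Step 5: the boundary label prevails

For a cube $\Lambda$, let $\mu_{i,\Lambda}$ be the nonnegative measure of Step 4, normalised. If $x$ does not have label $i$, then $x\in\bar\gamma\cup\mathrm{Int}\,\gamma$ for a unique external contour $\gamma$.

Fix $\gamma$, and sum the terms in which $\gamma$ is external and the label of $x$ is not $i$. The result is $\Phi(\gamma)$ times an exterior sum times an interior sum. The restriction involves labels only. So by nonnegativity, the interior sum lies between $0$ and $\prod_jZ_j(\mathrm{Int}_j\gamma)$.

The exterior sum multiplied by $\theta_i^{|\gamma|}\prod_jZ_i(\mathrm{Int}_j\gamma)$ equals $\theta_i^{\#\Lambda}\Xi'$. Here $\Xi'$ is $\Xi_i(\Lambda)$ with the contours deleted that surround $\bar\gamma$ or come within distance $1$ of it. Deleting them one at a time gives $0<\Xi'\le e^{|\gamma|}\Xi_i(\Lambda)$ for large $\tau$. Consequently
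$$\mu_{i,\Lambda}(\text{label of }x\ne i)\le\sum_{\gamma:\ x\in\bar\gamma\cup\mathrm{Int}\,\gamma}|K(\gamma)|\,e^{|\gamma|}\le10^{-3}3^{-d},\tag{4.5}$$
once $\tau$ is large enough in terms of $d$.

### Step 6: infinite volume

Under $\mu_{i,\Lambda}$, consider deleting a cluster of free atoms, or a molecule away from the boundary. This respects the boundary condition. It removes the weight $w$ of the deleted object, and otherwise removes only factors in $[0,1]$. So, away from the boundary, the joint intensity of distinct clusters $A_1,\dots,A_r$ is at most $\prod_sw(A_s)\,dA_s$.

By (3.1) and a count of spanning trees, the non-molecular clusters of $\ell$ atoms through a given point have total weight at most $(C\zeta)^\ell$. A count of spanning forests gives a summable bound for clusters through several given points. Thus cluster sizes have exponential tails, and each correlation function of the atoms is bounded, uniformly in $\Lambda$.

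The local densities are therefore uniformly integrable. Along a subsequence $\Lambda\uparrow\mathbb Z^d$, the expectations of all bounded local measurable functions converge. By (4.2), $\mu_{i,\Lambda}$ satisfies the DLR equation in any fixed bounded region once $\Lambda$ is large. The range is finite, so the limit $\mu$ is a Gibbs measure. It inherits (4.5) and the bounds just obtained.

The Georgii–Nguyen–Zessin formula [NZ], applied once for each atom, shows that distinct clusters have joint intensity
$$\prod_{s<s'}b(A_s,A_{s'})\ \mathbb E_\mu\Big[\prod_sb(A_s,X)\Big]\prod_sw(A_s)\,dA_s .\tag{4.6}$$
In particular, the mean number of molecules of type $j$ in a cell of $B_x$ is $\lambda_j\,\mathbb E\,b(m,X)$. Here $m$ has type $j$ and is sampled as in Lemma 3.3, independently of $X$.

With probability at least $1-10^{-3}$, all labels on $N(x)$ equal $i$. The mean number of molecules in these blocks is at most $C\lambda$. So (3.3) gives
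$$\mathbb E\,b(m,X)\le10^{-3}+\eta\quad(j\ne i),\qquad\mathbb E\,b(m,X)\ge1-10^{-3}-C\lambda\eta\quad(j=i).$$
For small $\eta$ this gives (4.1) in every cell.

Finally, average $\mu$ over translations in growing cubes and pass to a subsequential limit. Then average over $O(d)$ in setting (a), or over $SO(d)$ in setting (b). These operations preserve the Gibbs property and the bounds on clusters and correlation functions. By uniform integrability they also preserve (4.1). This proves Proposition 4.1. ∎

## 5. Proofs of the theorems

For superstable potentials of finite range, $p$ exists and is convex in $(\beta,\log z)$. For positive densities below close packing, $f$ exists, $-\beta f$ is convex in $\beta$, and
$$-\beta f(\beta,\rho)=\inf_z\,\big(p(\beta,z)-\rho\log z\big).\tag{5.1}$$
See [Ru1, §§3.3–3.4]. Without a hard core, all positive densities are allowed. We also need one half of the variational principle.

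**Lemma 5.1.** Let $\mu$ be a translation-invariant Gibbs measure at $(\beta,z)$ with bounded pair correlation function, density $\rho$ and energy density $e$. Then for all $\beta',z'>0$,
$$p(\beta',z')\ge p(\beta,z)+\rho\log(z'/z)-e\,(\beta'-\beta).\tag{5.2}$$

*Proof.* Let $\phi$ be the density of $X\cap\Lambda$ with respect to $dX$, for a cube $\Lambda$, and put $S=\int\phi\log\phi\,dX$. With any boundary condition, the partition function of $\Lambda$ is at least the free partition function of the concentric cube whose side is shorter by $1$. The DLR equation and Jensen's inequality therefore give
$$S\le\big(\rho\log z-\beta e-p(\beta,z)\big)|\Lambda|+o(|\Lambda|).$$
By Jensen's inequality again, the logarithm of the free partition function at $(\beta',z')$ is at least $(\rho\log z'-\beta'e)|\Lambda|-S-o(|\Lambda|)$. ∎

By (3.1) and (4.6), free atoms have density $O(\zeta)$. So the density $\rho_i$ of $\mu_i$ satisfies
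$$k^{-d}\rho_i=\sum_ja_{ij}n_j+o(1)\qquad(\beta\to\infty).\tag{5.3}$$

**Proof of Theorem 1.** Use setting (a) with $q=2$, $(n_1,n_2)=(n,2n)$ and $h=0$. Choose $\kappa_1$ small. Then choose $\kappa_2$, by continuity, so that $v_2=v_1^2/\lambda$. The potential is now fixed and does not depend on $\beta$.

Put $\bar z^{\,n}=(\lambda+s)/v_1$ with $s\in[-1,1]$. By (3.2), as $\beta\to\infty$ and uniformly in $s$,
$$\lambda_1\to\lambda+s,\qquad\lambda_2\to\lambda+2s+s^2/\lambda.$$
So Proposition 4.1 applies for every large $\beta$. The difference $P_2-P_1$ is negative at $s=-1$ and positive at $s=1$. It vanishes at some intermediate value, which defines $z_c(\beta)$.

By (4.1) and (5.3), $k^{-d}\rho_1\le1.03\,n\lambda+o(1)$ and $k^{-d}\rho_2\ge1.98\,n\lambda$. By Lemma 5.1, both densities are subgradients of $p$ as a function of $\log z$. Hence $p(\beta,\cdot)$ is not differentiable at $z_c(\beta)$. ∎

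**Proof of Theorem 2.** Use setting (b) with $h=0$, and define $z_\pm$ by $z_\pm^nv_1=\lambda\pm1$. For large $\beta$ and $\bar z\in[z_-,z_+]$, Proposition 4.1 applies, and $P_1=P_2$.

The Gibbs measure $\mu_1$ is $G^+$-invariant. On average it has at least $0.99\lambda$ molecules of type 1 per cell, and at most $0.01\lambda$ of type 2. Every reflection exchanges these two densities, so no reflection preserves $\mu_1$. ∎

**Proof of Theorem 3.** Use setting (a) with $q=3$, $(n_1,n_2,n_3)=(n,n,2n)$ and $\bar z=1$.

*A triple point.* We parametrise $h$ by $(\lambda_1,\lambda_2,\lambda_3)\in[\lambda-1,\lambda+1]^3$, using (3.2). For large $\beta$ we have $|h_i-\log(\lambda/v_i)|\le1$. Fix $\kappa_2$ and $\kappa_3$. Then take $\kappa_1$ so small that
$$h_1\ge100\,(1+|h_2|+|h_3|)$$
throughout the cube, for all large $\beta$.

The continuous map $(\lambda_i)\mapsto(\lambda+\lambda_i-P_i)$ sends the cube into itself. At a Brouwer fixed point all $P_i$ equal $\lambda$. So for every large $\beta$ there is an $h$ for which the Gibbs measures $\mu_1,\mu_2,\mu_3$ coexist.

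*The energies.* Let $e_i$ be the energy density of $\mu_i$. We claim that
$$-k^{-d}\beta(e_i+\rho_i)=\sum_ja_{ij}h_j+o(1)\qquad(\beta\to\infty).\tag{5.4}$$
We estimate the contributions to $\beta(e_i+\rho_i)$ using (4.6).

* Free atoms, and interacting pairs that involve a free atom, have density $O(\zeta)$. They contribute $O(\beta\zeta)=o(1)$.
* Pairs of molecules with mutual energy $U\ge0$ contribute at most a constant times an integral of $\beta Ue^{-\beta U}$ over a fixed bounded set. This tends to $0$ by dominated convergence.
* A molecule of type $j$ contributes $\beta U'-h_j$, where $U'=H_0(m)+n_j\ge0$. Its weight is $e^{h_j-\beta U'}$, so the term $\beta U'$ contributes $o(1)$ for the same reason.

This proves (5.4). By (4.1), (5.3) and (5.4), for large $\beta$ the three points
$$\Big(\frac{\rho_i}{n\lambda k^d},\ -\frac{\beta(e_i+\rho_i)}{h_1\lambda k^d}\Big)$$
are within $1/10$, in each coordinate, of $(1,1)$, $(1,0)$ and $(2,0)$. Hence the points $(\rho_i,e_i)$ are not collinear. Fix such a $\beta=\beta_c$ and the corresponding potential $V^h$, and put $z_c=e^{-\beta_c}$.

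*The corner.* As in [O2], a two-dimensional set of supporting slopes of the pressure produces a canonical singularity. Inequality (5.2) at $(\beta_c,z_c)$ holds for every $(\rho,e)$ in the triangle with vertices $(\rho_i,e_i)$. Let $\rho$ lie in the interior of the projection of this triangle. It is then below close packing, and (5.1) gives
$$-\beta f(\beta,\rho)\ge p(\beta_c,z_c)-\rho\log z_c-e\,(\beta-\beta_c),$$
with equality at $\beta=\beta_c$. This holds for a nondegenerate interval of values $e$. So the convex function $-\beta f(\beta,\rho)$ has a corner at $\beta_c$, which means that $\partial^-_\beta f>\partial^+_\beta f$ there. Multiplying the potential by $\beta_c$ moves the corner to $\beta=1$. ∎
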